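\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
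\DeclareMathOperator{\diam}{diam}

\title[Homogenization of HJ equations faster than $\ep^{1/2}$]
{Stochastic homogenization of viscous Hamilton-Jacobi equations in dynamic random environment at a rate faster than $\ep^{1/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove error estimates for the homogenization of convex first and second order Hamilton-Jacobi equations with coefficients that are random in space and time. If the environment has finite range of dependence in time and is strongly mixing, with no assumption on the rate of mixing, then in every dimension the error is $O(\ep^{1/2+\delta})$ for some $\delta>0$. In the second order case the Hamiltonian is uniformly convex, and the diffusion matrix is random and, for superquadratic growth, possibly degenerate. In particular, the Kardar-Parisi-Zhang equation with a bounded Lipschitz forcing of this kind has growth exponent strictly less than $1/2$. The earlier rate in dynamic environments concerned first order equations and had exponent $1/2$.
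\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper is about the speed of convergence, as $\ep\to0$, of the solution $u^\ep=u^\ep(x,t,\om)$ to
\begin{equation}\label{eq:eps}
\left\{
\begin{aligned}
&u^\ep_t-\ep\tr\left(A\left(\frac x\ep,\frac t\ep,\om\right)D^2u^\ep\right)+H\left(Du^\ep,\frac x\ep,\frac t\ep,\om\right)=0&\quad&\text{in }\R^d\times(0,\infty),\\
&u^\ep=u_0&\quad&\text{on }\R^d\times\{0\}.
\end{aligned}
\right.
\end{equation}
Here $A\ge0$, the Hamiltonian $H$ is convex and grows like $|p|^\gamma$ in the gradient, and $(A,H)$ is a stationary random field on space-time. Section~\ref{sec:prelim} contains the exact hypotheses.

The qualitative theory provides a deterministic convex function $\ol H$ such that $u^\ep$ converges almost surely to the solution of
\begin{equation}\label{eq:hom}
\ol u_t+\ol H(D\ol u)=0\quad\text{in }\R^d\times(0,\infty),\qquad \ol u(\cdot,0)=u_0.
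\end{equation}
When the environment is renewed after each unit of time, $u^\ep$ is built from about $1/\ep$ independent layers, and the central limit theorem suggests an error of order $\ep^{1/2}$. This is indeed the error for a forcing that depends on time only. We show that strong mixing, however slow, improves the exponent: there is $\delta>0$ such that, for Lipschitz $u_0$ and $R>0$,
\begin{equation}\label{eq:rate}
\sup_{|x|\le R,\ 0\le t\le R}|u^\ep(x,t,\om)-\ol u(x,t)|\le\mathcal X_\ep(\om)\,\ep^{\frac12+\delta},
\end{equation}
where $\mathcal X_\ep$ has an exponential moment bounded uniformly in $\ep$.

Besides its role in stochastic control and in the large deviations of diffusions, the equation with $\ep=1$ is a basic model of random growth. The choice $A=Id$, $H=|p|^2-V(x,t,\om)$ is the equation of Kardar, Parisi and Zhang \cite{KPZ}. Its solutions are expected to fluctuate like $t^\chi$, with $\chi=1/3$ if $d=1$ and with a smaller $\chi$ if $d\ge2$; see Bakhtin and Khanin \cite{BK} for the conjectures about general convex Hamiltonians. The value $1/3$ is known for special one dimensional models, such as the equation driven by space-time white noise \cite{BQS}. In this language, \eqref{eq:rate} says that $\chi<1/2$.

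For time independent media, qualitative homogenization is due to Souganidis \cite{So} and Rezakhanlou and Tarver \cite{RT} in the first order case, and to Lions and Souganidis \cite{LS} and Kosygina, Rezakhanlou and Varadhan \cite{KRV} in the viscous case. Algebraic rates under finite range of dependence were found by Armstrong, Cardaliaguet and Souganidis \cite{ACS} and Armstrong and Cardaliaguet \cite{AC}. In dynamic environments, Kosygina and Varadhan \cite{KV} treated $A=Id$, Schwab \cite{Sch} treated $A=0$, and Jing, Souganidis and Tran \cite{JST} allowed a random degenerate $A$ when $\gamma>2$. Guo, Jing, Tran and Zhang \cite{GJTZ} recently obtained the rate $\ep^{1/2}$, up to a slowly varying factor. They consider $A=0$, unit range of dependence in time, and Lagrangians whose oscillation in $(x,t)$ is controlled independently of the velocity. They assume no mixing in space and conjecture that $1/2$ is optimal in that generality. We know of no earlier rate for the viscous equations of \cite{JST}.

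Going below the diffusive scale is a classical problem in first passage percolation, posed by Kesten \cite{Ke}. Benjamini, Kalai and Schramm \cite{BKS} gained a logarithm in the variance by hypercontractivity. Their method was adapted to a first order Hamilton-Jacobi equation by Matic and Nolen \cite{MN}, to directed polymers by Alexander and Zygouras \cite{AZ}, and to discrete growth models by Chatterjee \cite{Ch}. Basu, Sidoravicius and Sly \cite{BSS} gained a power for a planar, rotationally invariant and positively associated percolation model, by gaining a constant factor on each of many scales. Our proof also gains a constant factor on many scales. In the present setting, however, the environment is not a product measure, there are no minimizing paths, nothing is assumed about the curvature of the effective Lagrangian $\ol L$, and, as stressed in \cite{JST}, uniform Lipschitz bounds are unavailable.

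We work with a version of the fundamental solution of \cite{LS,JST}. Assuming that its error is at most $\kappa\sqrt k$ on a long range of times $k\le n$, we prove that on the next range the same holds with $\kappa/2$. There are three main ingredients. First, a smoothed minimum of subsolutions is almost a subsolution. This lets us replace minimizing paths by nearly optimal chains of points. Second, we compare the environment with a longer one, in which fresh time slabs have been inserted. For a suitably chosen endpoint this barely changes the expected cost, and we deduce that the cost is insensitive to spatial translations of a block of time. This substitutes for a Lipschitz estimate. Third, if the variance were nearly additive in time, the cost would be close to a sum of functions of short time intervals. Such functions decorrelate under translations longer than the width of the optimal chain on those intervals. The convexity of $\ol L$ alone guarantees that some translations are long in this sense and yet harmless in the previous one. Averaging over translations is an idea of \cite{BKS}, and the passage from random to nonrandom errors follows Alexander \cite{Al}.

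The exponent $\delta$ that we obtain is very small, far from the value $1/6$ predicted for $d=1$. We do not treat viscous equations with $\gamma<2$, or with $\gamma=2$ and degenerate $A$.

Section~\ref{sec:prelim} states the assumptions and the results, and Section~\ref{sec:det} collects the PDE arguments. In Section~\ref{sec:long} we carry out the induction on scales, taking for granted a concentration estimate that is proved in Section~\ref{sec:conc}. Section~\ref{sec:rate} derives \eqref{eq:rate}.

\subsection*{Notations}
A point of $\R^{d+1}$ is written $a=(x_a,t_a)$, and $v_a=x_a/t_a$ when $t_a>0$. We identify $z\in\R^d$ with $(z,0)$ and put $\iota=(0,1)$. Balls $B_r(x)\subset\R^d$ are closed, and $B_r=B_r(0)$. Every point of $\R^d$ is within distance $1/2$ of the lattice $\Y=d^{-1/2}\Z^d$. We set
\[
q=\frac\gamma{\gamma-1},\qquad \Theta(x,t)=t\left(1+|x/t|^q\right),\qquad \alpha_0=\left(1-\frac q2\right)_+,
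\]
and fix $\alpha_0<\alpha<\beta<1/2$. Unless otherwise stated, $c$ and $C$ are positive constants that depend only on $d$ and on the constants $\gamma$ and $C_0$ below.

\section{Assumptions, the fundamental solution, and the error estimates}\label{sec:prelim}

\subsection{The setting and the assumptions}
Fix $d\ge1$, $\gamma>1$ and $C_0\ge1$. An environment is a pair $\om=(\sigma,H)$, where $\sigma=\sigma(x,t)$ is matrix valued, $A=\sigma\sigma^T$ and $H=H(p,x,t)$, such that
\begin{enumerate}
\item[(A1)] $\sigma$ is bounded by $C_0$ and $C_0$-Lipschitz, and
\[
|H(p,x,t)-H(p,y,s)|\le C_0(1+|p|^\gamma)(|x-y|+|t-s|),
\]
\item[(A2)] $H$ is convex in $p$ and $C_0^{-1}|p|^\gamma-C_0\le H(p,x,t)\le C_0(|p|^\gamma+1)$.
\end{enumerate}
We call $H$ uniformly convex if for each $(p,x,t)$ there is $\xi\in\R^d$ with
\[
H(p',x,t)\ge H(p,x,t)+\xi\cdot(p'-p)+C_0^{-1}|p'-p|^\gamma\quad\text{for all }p'.
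\]
For example, $|p|^\gamma$ with $\gamma\ge2$ has this property. We require one of the following alternatives, the same for all environments:
\begin{enumerate}
\item[(A3)] (a) $A\equiv0$; or (b) $\gamma>2$ and $H$ is uniformly convex; or (c) $\gamma=2$, $H$ is uniformly convex and $A\ge C_0^{-1}Id$.
\end{enumerate}

The set $\Om$ of environments is a compact metric space under local uniform convergence, on which $\R^{d+1}$ acts by $\tau_a\om=\om(\cdot+a)$. Let $\cF(U)$ be the $\sigma$-algebra generated by the coefficients in $U\subset\R^{d+1}$. We consider a Borel probability measure $\bP$ on $\Om$ such that
\begin{enumerate}
\item[(P1)] $\bP$ is invariant under all $\tau_a$,
\item[(P2)] $\cF(\{t\le0\})$ and $\cF(\{t\ge1\})$ are independent,
\item[(P3)] there is a function $\mathsf a(r)$, tending to $0$ as $r\to\infty$, with $|\bP[E\cap E']-\bP[E]\bP[E']|\le\mathsf a(r)$ whenever $E\in\cF(U)$, $E'\in\cF(U')$ and $U,U'$ are half-spaces at distance at least $r$.
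\end{enumerate}
Any stationary field with unit range of dependence satisfies (P1)--(P3). We refer to (A1)--(A3) and (P1)--(P3) together as (A).

\subsection{The fundamental solution}
By a solution we mean a bounded continuous viscosity solution of
\begin{equation}\label{eq:one}
u_t-\tr(A(x,t)D^2u)+H(Du,x,t)=0
\end{equation}
on a strip of finite height. Writing $\lambda p$ as a convex combination of $p$ and a small fixed multiple of $p$, we get from (A2)
\begin{equation}\label{eq:lambda}
H(\lambda p,x,t)\le\lambda H(p,x,t)+(1-\lambda)(C-c|p|^\gamma)\quad\text{for }\lambda\in[1/2,1].
\end{equation}
After a subsolution is multiplied by $\lambda<1$, the last term absorbs the error that (A1) produces in the doubling of variables. Hence the comparison principle holds for bounded sub- and supersolutions, and the Cauchy problem is well posed; see \cite{CIL,AT2}.

As in the metric problem of \cite{AT1}, we use a source of unit size. Let $w^\ell_a$ be the solution with data $\ell\min\{1,\dist(\cdot,B_1(x_a))\}$ at time $t_a$. The fundamental solution $w_a$ is the increasing limit of $w_a^\ell$ as $\ell\to\infty$. By comparison, every solution $u$ satisfies
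\begin{equation}\label{eq:max}
u\le\max_{B_1(x_a)}u(\cdot,t_a)+w_a\quad\text{for }t\ge t_a.
\end{equation}

\subsection{Main theorems}
We begin with the long time behavior of $w_0$. The proof is completed at the end of Section~\ref{sec:long}.

\begin{theorem}\label{t.fund}
Assume {\upshape(A)}. There are a convex superlinear function $\ol L:\R^d\to\R$, an exponent $\delta=\delta(d,\gamma,C_0)>0$ and a constant $C$, which depends also on $\mathsf a$, such that, for all $x\in\R^d$ and $t\ge3$,
\[
\E\exp\left(\frac{|w_0(x,t)-t\ol L(x/t)|}{C(1+|x/t|^q)\,t^{\frac12-\delta}}\right)\le2.
\]
\end{theorem}

Let $\ol H$ be the Legendre transform of $\ol L$ and let $\ol u$ solve \eqref{eq:hom}. The rate of homogenization is as follows.

\begin{theorem}\label{t.rate}
Assume {\upshape(A)}. There is $\delta=\delta(d,\gamma,C_0)>0$ and, for each $R\ge1$, a constant $C$ depending also on $R$ and $\mathsf a$, such that, for all $\ep\in(0,1]$,
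\[
\E\exp\left(\frac1{C\ep^{\frac12+\delta}}\ \sup_{u_0}\ \sup_{B_R\times[0,R]}|u^\ep-\ol u|\right)\le2.
\]
The first supremum is over all bounded $R$-Lipschitz initial data.
\end{theorem}

Taking $u_0=0$ and $\ep=1/t$ gives the bound on the growth exponent.

\begin{corollary}
Assume {\upshape(A)}. If $u$ solves \eqref{eq:one} with $u(\cdot,0)=0$, then, for $t\ge1$,
\[
\Var u(0,t)\le\E|u(0,t)+t\ol H(0)|^2\le Ct^{1-2\delta}.
\]
\end{corollary}

Two examples explain the hypotheses. If $H=|p|^\gamma-V(t,\om)$ and $u_0=0$, then $u^\ep=\ep\int_0^{t/\ep}V$, and the error is in general of order $\ep^{1/2}$. Thus (P3) cannot be omitted. If $A=Id$, $H=(|p|-1)_+^\gamma$ and $u_0=\min\{|x|,1\}$, then $u^\ep$ solves the heat equation and the error is again of order $\ep^{1/2}$. Thus convexity alone is not enough when $A\ne0$.

\section{Deterministic properties of the fundamental solution}\label{sec:det}

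In this section we assume only (A1)--(A3). We first record bounds on $w_0$ and a Harnack inequality.

\begin{lemma}\label{l.bounds}
{\upshape(i)} We have $w_0\le C$ on $B_{1/2}\times[0,1]$ and, for $t>0$,
\[
c\,t^{1-q}(|x|-1)_+^q-Ct\le w_0(x,t)\le C+C\Theta(x,t).
\]
{\upshape(ii)} If $u$ is a solution for positive times, $t\ge1$ and $t'\ge t+1$, then
\begin{equation}\label{eq:har}
u(x,t')\le u(y,t)+C\Theta(x-y,t'-t).
\end{equation}
\end{lemma}

\begin{proof}
(i) Following Lasry and Lions \cite{LL}, let $\psi(x)=(1-|x|^2)^{-r}$ with $(r+1)\gamma>r+2$. For every $v$, the function $\psi(x-tv)+C(1+|v|^q)t$ is a strict supersolution in $\{|x-tv|<1\}$ that blows up on the lateral boundary. This gives the upper bounds. Next, take a bounded smooth $\phi$ that equals $p\cdot x-|p|$ on a large ball and satisfies $|D\phi|\le|p|$ and $|D^2\phi|\le1$. Then $\phi-Ct(1+|p|^\gamma)$ is a subsolution, so it lies below $w_0$. Optimizing in $p$ gives the lower bound.

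(ii) In case (a), this follows from $u_t+c|Du|^\gamma\le C$. In case (b) we have $q<2$, and we use the barrier
\[
Kt^{1-q}(|x|^2+t)^{q/2}+K'(t^{1-q/2}+t),\qquad 1\ll K\ll K',
\]
centered at $(y,t)$; compare \cite{CS} and \cite[Lemma 3.2]{JST}. Its Hessian is $O(Kt^{-q/2})$. The negative part of its time derivative is $O(Kt^{-q/2})$ where $|x|^2\le t$, and is dominated by the gradient term elsewhere. It is therefore a supersolution. As $t\to0$, it tends to $0$ at $x=0$ and to $\infty$ elsewhere, and \eqref{eq:har} follows.

In case (c), $e^{Ct-\theta_1u}$ is a supersolution of $z_t=\tr(AD^2z)$ for small $\theta_1>0$, and $e^{-Ct-\theta_2u}$ is a subsolution for large $\theta_2$. We use the two Krylov-Safonov estimates \cite{IS}. For some $r_0>0$, the $L^{r_0}$ average of a positive supersolution over a parabolic cylinder is at most $C$ times its infimum over a later cylinder. For every $r>0$, the supremum of a positive subsolution over a cylinder is at most $C(r)$ times its $L^r$ average over a slightly larger one. With $r=r_0\theta_1/\theta_2$ these give $u(x,t+h^2)\le u(y,t)+C$ whenever $|x-y|\le h\le1/2$ and $t\ge1$. Iterating along a segment proves \eqref{eq:har}.
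\end{proof}

The minimum of two subsolutions of a viscous equation need not be a subsolution. The next lemma provides a substitute; an exponential change of variables serves a similar purpose in \cite{AC}. Given $k\ge1$, we put
\[
\theta=\theta_0k^{-\alpha_0},
\]
where $\theta_0\in(0,1]$ is a small constant.

\begin{lemma}\label{l.soft}
Let $u_1,\dots,u_r$ be continuous subsolutions of \eqref{eq:one} in an open set, with continuous right hand sides $h_i$. Then $u=-\theta^{-1}\log\sum e^{-\theta u_i}$ is a subsolution with right hand side $\sum\pi_ih_i+C/(k\theta)$, where $\pi_i=e^{\theta(u-u_i)}$.
\end{lemma}

\begin{proof}
By (A1) and the theorem on sums \cite[Theorem 3.2]{CIL}, the space-time sup-convolutions of $u_i$ are locally subsolutions up to an error $o(1)(1+|p|^\gamma)$. After multiplication by $\lambda$ close to $1$, the error is $o(1)$, by \eqref{eq:lambda}. By stability we may thus assume that the $u_i$, and hence $u$, are semiconvex. It is then enough, by Jensen's lemma \cite[Lemma A.3]{CIL}, to argue at points of twice differentiability. There $u_t=\sum\pi_i\partial_tu_i$, $Du=\sum\pi_iDu_i$ and
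\[
D^2u=\sum\pi_iD^2u_i-\theta\sum\pi_i(Du_i-Du)\otimes(Du_i-Du).
\]
In case (a) we conclude by convexity. Otherwise, the left hand side of \eqref{eq:one} is at most
\[
\sum\pi_i\left(h_i+C\theta|Du_i-Du|^2-c|Du_i-Du|^\gamma\right).
\]
The last two terms add up to at most $0$ if $\gamma=2$, and to at most $C\theta^{\gamma/(\gamma-2)}\le C/(k\theta)$ if $\gamma>2$.
\end{proof}

\begin{lemma}\label{l.super}
If $u$ is a solution and $0<t'-t\le k$, then
\[
e^{-\theta u(x,t')}\le C\sum_{y\in\Y}\exp\Big(-\theta\min_{B_1(y)}u(\cdot,t)-\theta w_{(y,t)}(x,t')\Big).
\]
\end{lemma}

\begin{proof}
Choose bounded smooth functions $\phi_r$, with first and second derivatives bounded by $1$, such that $\phi_r\le\inf u(\cdot,t)$ outside $B_{r-1}$ and $\phi_r\to\infty$ pointwise as $r\to\infty$. Apply Lemma~\ref{l.soft} to the subsolution $\phi_r(x)-C(t'-t)$ and the solutions $\min_{B_1(y)}u(\cdot,t)+w^\ell_{(y,t)}$, $y\in\Y\cap B_r$. The resulting function lies below $u$ at time $t$. Use comparison, and let $\ell\to\infty$ and then $r\to\infty$.
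\end{proof}

Set $\cL(a,b)=\min_{B_1(x_b)}w_a(\cdot,t_b)$. For $t_b-t_a\ge3$ we define the \emph{cost}
\[
T(a,b)=\cL(a+\iota,b-\iota)+C,
\]
with $C$ large. It is lower semicontinuous in $(a,b,\om)$, which ensures the measurability of the infima taken below. The induction on scales uses only the following four properties.

\begin{proposition}\label{p.T}
{\upshape(T1)} $T(a+a',b+a',\om)=T(a,b,\tau_{a'}\om)$, the value $T(a,b,\om)$ depends only on $\om$ in $\{t_a+1\le t\le t_b-1\}$, and
\[
c\,\Theta(b-a)-C(t_b-t_a)\le T(a,b)\le C\Theta(b-a).
\]

\noindent{\upshape(T2)} $T(a,b)\le T(a,a')+T(a',b)$.

\smallskip
\noindent{\upshape(T3)} Let $t_b-t_a=Nk$ with $N\in\mathbb N$ and $k\ge3$, and put $t_i=t_a+ik$. There are points $y_0'=x_a$, $x_1',y_1',\dots,x_{N-1}',y'_{N-1}$, $x_N'=x_b$ such that
\[
\sum_{i=1}^NT\big((y'_{i-1},t_{i-1}),(x'_i,t_i)\big)+c\sum_{i=1}^{N-1}|y_i'-x_i'|^q\le T(a,b)+CNk^\alpha(1+|v_{b-a}|^q).
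\]

\noindent{\upshape(T4)} Put $T^*(a,b)=T(a,b)$ if $t_b-t_a\ge5$, and $T^*(a,b)=c|x_b-x_a|^q$ if $0\le t_b-t_a<5$. Let $k=t_b-t_a\ge5$, let $U\subset\R^{d+1}$ be bounded and open, and let $\om$ and $\om'$ agree on $U\cap\{t_a+1\le t\le t_b-1\}$. Then
\begin{multline*}
\min\Big\{T(a,b,\om),\ \inf_{a',b'}\big[T^*(a,a',\om)+T^*(b',b,\om')\big]\Big\}\\
\le T(a,b,\om')+Ck^\alpha\big(1+|v_{b-a}|^q+\log(2+\diam U)\big).
\end{multline*}
The infimum is over points with $|a'-b'|+\dist(a',U^c)\le C$ such that $t_{a'}-t_a\in\Z\cap[0,k+2]$ and $t_{b'}-t_a\in\Z\cap[0,k]$.
\end{proposition}

\begin{proof}
{\itshape Step 1.} Property (T1) follows from uniqueness and Lemma~\ref{l.bounds}(i). By \eqref{eq:har}, the maximum of $w^\ell_{a+\iota}$ over $B_1(x_{a'})$ at time $t_{a'}+1$ is at most $\cL(a+\iota,a'-\iota)+C$. Now \eqref{eq:max} gives (T2).

\smallskip
{\itshape Step 2: Proof of {\upshape(T3)}.} Lemma~\ref{l.super}, applied to $w_a^\ell$ with $\ell\to\infty$, gives
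\[
e^{-\theta\cL(a,b)}\le C\sum_{y\in\Y}e^{-\theta\cL(a,(y,t))-\theta\cL((y,t),b)}
\]
for any points $a,b$ and any intermediate time $t\ge t_b-k$. We use this to cut $\cL=\cL(a+\iota,b-\iota)$ at the times $t_i\pm1$, $0<i<N$, starting with the last. Since $(1+|y|)^{-d-1}$ is summable on $\Y$, we find a chain of $2N-1$ pieces, with values $\cL_r$ and displacements $\Delta_r$, such that
\[
\sum\cL_r\le\cL+\frac C\theta\sum\log(2+|\Delta_r|)\le\cL+CNk^\alpha+\frac1k\sum|\Delta_r|.
\]
By Lemma~\ref{l.bounds}(i), $|\Delta_r|\le\cL_r+Ck$ and $|\cL|\le CNk(1+|v_{b-a}|^q)$. Hence $\sum\cL_r\le\cL+CNk^\alpha(1+|v_{b-a}|^q)$. Up to constants, the long pieces are the costs in (T3), and each short piece is at least $c|\Delta_r|^q$.

\smallskip
{\itshape Step 3: Proof of {\upshape(T4)}.} If $\dist(a,U^c)\le4$, take $a'=b'=a$. Otherwise let $0\le\chi\le1$ be a smooth function supported in $U$, with derivatives up to order two bounded by $C$, and equal to $1$ at distance $1$ or more from $U^c$. Put $\lambda=1-1/k$, $u=w^\ell_{a+\iota}(\cdot,\om)$ and
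\[
\tilde u=\lambda u-(\gamma+3)\theta^{-1}\log\chi.
\]
Since $H(\lambda p+p')\le\lambda H(p)+k^{-1}H(kp')$, the function $\tilde u$ is a subsolution for $\om'$ in $\{\chi>0,\ t_a+1<t<t_b-1\}$, with a right hand side at most $C/k+k^C\chi^{-\gamma-3}\mathbf 1_{\{\chi<1\}}$.

Consider the points $o=(y,t)$, with $y\in\Y$, $t-t_a\in\{1,2,\dots\}$ and $t<t_b-1$, whose cell $Q_o=B_{1/2}(y)\times[t,t+1]$ meets $\{0<\chi<1\}$. From time $t_o$ on, let
\[
u_o=\lambda\min_{Q_o}u-C'\theta^{-1}\log k+w^\ell_o(\cdot,\om').
\]
Apply Lemma~\ref{l.soft} to $\tilde u$, the $u_o$ and the subsolution $\ell-C(t-t_a)$. On $Q_o$ the weight of $\tilde u$ is at most $e^{\theta(u_o-\tilde u)}\le Ck^{-C'}\chi^{\gamma+3}$. For large $C'$, the smoothed minimum is thus a subsolution with right hand side $C/(k\theta)$. This remains true where $\chi=0$, because $e^{-\theta\tilde u}$ vanishes there to order higher than two. The smoothed minimum is bounded, is nonpositive on $B_1(x_a)$ at time $t_a+1$, and jumps down when a new $u_o$ enters. Comparing and letting $\ell\to\infty$, we get
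\[
\min\Big\{\lambda\cL(a+\iota,b-\iota,\om),\ \min_o\big[\lambda\min_{Q_o}w_{a+\iota}(\cdot,\om)+\cL(o,b-\iota,\om')\big]\Big\}\le\cL(a+\iota,b-\iota,\om')+\frac C\theta\log(k+\diam U).
\]
All the quantities on the left are at least $-Ck$, and $\cL(a+\iota,b-\iota,\om')\le C\Theta(b-a)$. So $\lambda$ can be replaced by $1$ within the allowed error. Finally take $a'=o+3\iota$ and $b'=o-\iota$. We have $\min_{Q_o}w_{a+\iota}\ge T^*(a,a')-C$, by \eqref{eq:har} if $t_o\ge t_a+2$ and by Lemma~\ref{l.bounds}(i) if $t_o=t_a+1$. The definition of $T$ and Lemma~\ref{l.bounds}(i) give $\cL(o,b-\iota)\ge T^*(b',b)-C$.
\end{proof}

\section{The long time behavior of the cost}\label{sec:long}

From now on we assume (A). Write $T(a)=T(0,a)$ and $m(a)=\E T(a)$. By (T1) and (P2), costs over nonoverlapping time intervals are independent. Since $m$ is subadditive, $g(a)=\lim_{r\to\infty}m(ra)/r$ exists, is convex and positively homogeneous, and satisfies $g\le m$. We define $\ol L(v)=g(v,1)$. By (T1), $c|v|^q-C\le\ol L(v)\le C(1+|v|^q)$.

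\subsection{Normalizations and the induction step}
To handle large velocities we consider, for all $\rho\ge1$ at once, the costs
\[
T_\rho(a,b)=\rho^{-q}\,T\big((\rho x_a,t_a),(\rho x_b,t_b)\big),
\]
with the corresponding $g_\rho$, $\ol L_\rho$ and $\ol H_\rho$. Fix $P$ so large that
\begin{equation}\label{eq:P}
\ol H_\rho(p)>\ol H_\rho(0)+2|p|+1\quad\text{for }|p|=P\text{ and all }\rho\ge1.
\end{equation}
Given $\rho$ and $|p|\le P$, choose $v_p\in\partial\ol H_\rho(p)$. Subtract $p\cdot(x_b-x_a)-\ol H_\rho(p)(t_b-t_a)$ from $T_\rho(a,b)$ and pass to the coordinates $(x-tv_p,t)$. We call the result a \emph{normalized cost}. In the new coordinates it satisfies (T1)--(T4) and (P1)--(P3), with constants and a mixing function that do not depend on $\rho$ or $p$. For a normalized cost,
\[
\ol L\ge\ol L(0)=0,\qquad m\ge g\ge0.
\]
By (T1), there are $V\ge2$ and $c_0\in(0,1)$ such that all normalized costs satisfy
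\begin{equation}\label{eq:V}
\ol L(v_a)>1\quad\text{and}\quad c_0g(a)\le T(a)\le g(a)/c_0\qquad\text{if }|v_a|\ge V.
\end{equation}
Put $W=V+\sup_{\rho,p}|v_p|$, and choose $C_1\ge1$ with $|T_\rho(a)-g_\rho(a)|\le C_1t_a$ for $|v_a|\le W$.

We say that $\sP_r(s,k)$ holds if
\[
\E\exp\Big(\pm\frac{T_\rho(a)-g_\rho(a)}s\Big)\le\exp\Big(1+\frac{t_a}k\Big)\qquad\text{for all }\rho\ge1,\ t_a\ge3,\ |v_a|\le r.
\]
This property is preserved when $s$ increases or $k$ decreases. Replacing $\rho$ by $\rho W$ shows that $\sP_1(s,k)$ implies $\sP_W(W^qs,k)$.

Given $n$ and $N_0$, we consider two choices of error scales $s_k$, for $n/N_0\le k\le n$:
\begin{enumerate}
\item[(I)] $s_k=C_1k$;
\item[(II)] $s_k=\kappa\sqrt k$, where $n^\beta\le s_n\le n/N_0$ and $\sP_W(s_k,k)$ holds for all these $k$.
\end{enumerate}
In both cases $\sP_W(s_k,k)$ holds, $s_k\le C_1k$, the ratio $s_k/k$ is nonincreasing, and $s_k/\sqrt k$ is nondecreasing. Case (I) starts the induction and case (II) continues it.

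\begin{proposition}\label{p.step}
Let $C_2=6d+7$. For each $\eta>0$ there are $N_0$, independent of $\mathsf a$, and $n_0$ such that, if $n\ge n_0$ and either {\upshape(I)} or {\upshape(II)} holds, then $\sP_1(C_2s_n,n/\eta)$ holds.
\end{proposition}

Until the proof of this proposition, and throughout Section~\ref{sec:conc}, $T$ is a normalized cost, (I) or (II) holds, and $n$ is large.

\subsection{Norms adapted to the effective Lagrangian}
For $n/N_0\le k\le n$, let
\[
\cK_k=\big\{v:\ \ol L(v)\le s_k/(C_1k)\big\}\subset B_V.
\]
Let $\|\cdot\|_k$ be the norm on $\R^d$ with unit ball $\frac k{2(d+1)}(\cK_k-\cK_k)$. Put $e_k=k(\bar v_k,1)$, where $\bar v_k$ is the centroid of $\cK_k$.

\begin{lemma}\label{l.geo}
For $n/N_0\le j\le k\le n$ we have
\begin{enumerate}
\item[(a)] $m(e_k+z)\le3s_k$ if $\|z\|_k\le2$;
\item[(b)] $g(x,t)\ge s_k(c\|x\|_k-t/k)$, \ $c|x|/k\le\|x\|_k\le C|x|/s_k$ \ and \ $\|k\bar v_k\|_k\le C$;
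\item[(c)] $(s_k/s_j)\|x\|_k\le\|x\|_j\le(k/j)\|x\|_k$;
\item[(d)] $\E e^{(c_0g(a)-T(a))/s_k}\le e^{1+t_a/k}$ and $\E e^{(T(a)-g(a)/c_0)/s_k}\le e^{1+t_a/k}$ for all $a$ with $t_a\ge3$.
\end{enumerate}
\end{lemma}

\begin{proof}
A convex body $\cK$ with centroid $\bar v$ satisfies $\bar v-\cK\subset d(\cK-\bar v)$, and hence $\bar v+\frac1{d+1}(\cK-\cK)\subset\cK$. In (a) we therefore have $g(e_k+z)\le s_k$, and $m-g\le2s_k$ by $\sP_W(s_k,k)$. Since $\ol L$ is convex and $\ol L(0)=0$, outside $\cK_k$ it is at least $s_k/(C_1k)$ times the gauge of $\cK_k$. Since $\ol L$ is locally Lipschitz, $B_{cs_k/k}\subset\cK_k\subset B_V$. These facts give (b). Convexity also gives $\cK_k\subset\cK_j\subset\frac{ks_j}{js_k}\cK_k$, which is (c). Finally, (d) follows from $\sP_W(s_k,k)$ if $|v_a|\le V$ and from \eqref{eq:V} otherwise.
\end{proof}

We have no useful modulus of continuity for $T$, so we regularize it. Fix $j\in[n/N_0,n]$ and a time interval $[t,t']$, and define
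\begin{equation}\label{eq:X}
X(x,y)=\inf_{x',y'}\Big\{m(e_j+x'-x)+T\big((x',t),(y',t')\big)+m(e_j+y-y')\Big\}.
\end{equation}
This depends only on the restriction of $\om$ to $\R^d\times[t+1,t'-1]$, which we call the \emph{core} of the interval. By Lemma~\ref{l.geo}(a),
\begin{equation}\label{eq:X1}
X(x,y)\le T\big((x',t),(y',t')\big)+6s_j\qquad\text{if }\|x-x'\|_j\le2\text{ and }\|y-y'\|_j\le2.
\end{equation}
Costs that end at time $t$ or start at time $t'$ are independent of the core. Hence (T2) gives
\begin{equation}\label{eq:X2}
X(x,y)\ge\E\big[T\big((x,t)-e_j,(y,t')+e_j\big)\,\big|\,\text{core}\big].
\end{equation}
Let $\cZ_j$ be a maximal $1$-separated set for $\|\cdot\|_j$ that contains $0$. A ball of radius $r\ge1$ in this norm contains at most $Cr^d$ of its points.

\subsection{From concentration to error estimates}
We call a point $b$ \emph{$\Lamb da$-stable} if $n\le t_b\le3n$, $m(b)\le\Lambda s_n$, and
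\begin{equation}\label{eq:stable}
m(b+e_{k_1}+\dots+e_{k_r})\ge m(b)-\Lambda(s_{k_1}+\dots+s_{k_r})
\end{equation}
for all $r\ge1$ and $k_1,\dots,k_r\in[n/N_0,n]$. The following estimate is proved in Section~\ref{sec:conc}.

\begin{proposition}\label{p.conc}
Let $\Lambda\ge1$ and $\eta'>0$. If $N_0$ is large enough, independently of $\mathsf a$, and $n$ is then large enough, every $\Lambda$-stable point $b$ satisfies $\E|T(b)-m(b)|\le\eta's_n$.
\end{proposition}

\begin{lemma}\label{l.alex}
Let $\eta>0$. If $N_0$ is large enough, independently of $\mathsf a$, and $n$ is then large enough, we have:
\begin{enumerate}
\item[(i)] $\E e^{-T(a)/s_n}\le e^{\eta t_a/n}$ for all $a$ with $t_a\ge3$;
\item[(ii)] $\E e^{T(b)/s_n}\le e^\eta$ for some $b$ with $n\le t_b\le3n$ and $|v_b|\le V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda$ be large, $j=n/\Lambda$, $s=s_j\le\Lambda^{-1/2}s_n$, and
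\[
\zeta=\sup_a\frac1{t_a}\log\E e^{-T(a)/2s}.
\]
Since $g(0,1)=0$, we have $\zeta\ge0$. By \eqref{eq:V}, the supremum may be restricted to $|v_a|\le V$.

\smallskip
{\itshape Step 1: A point at scale $n$.} Fix $a$ with $|v_a|\le V$. For $r\in\mathbb N$, (T2) and independence give $\E e^{-T(ra)/2s}\ge(\E e^{-T(a)/2s})^r$. For large $r$, apply (T3) to $T(ra)$ with $N$ intervals of a common length $n'\in[n,n+1]$. Round the points $x_i',y_i'$ to $x_i,y_i\in\cZ_j$, and let $X_i$ be \eqref{eq:X} on the $i$th interval. We have $c|z|^q\ge s\|z\|_j-C$ and, for large $n$, also $n^\alpha\le s$. So \eqref{eq:X1} gives
\[
\sum_iX_i(y_{i-1},x_i)+s\sum_i\|y_i-x_i\|_j\le T(ra)+CNs.
\]
We exponentiate, sum over all sequences in $\cZ_j$, and use independence, \eqref{eq:X2} and Jensen's inequality. Letting $r\to\infty$ and taking the supremum over $a$, we obtain
\[
e^{n\zeta}\le C\sup_{x\in\R^d,\ n'\in[n,n+1]}\ \sum_{y\in\cZ_j}\E\exp\Big(-\frac1{2s}T\big((y-x,n')+2e_j\big)\Big).
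\]
By Lemma~\ref{l.geo}(b,d), each term is at most $e^{C\Lambda-c\|y-x\|_j}$. The terms with $\|y-x\|_j\ge C'\Lambda$ are therefore negligible, and there are at most $C\Lambda^d$ others. Thus some $b$ with $n\le t_b\le2n$ satisfies
\begin{equation}\label{eq:b}
\E e^{-T(b)/2s}\ge c\Lambda^{-d}e^{n\zeta}.
\end{equation}
Lemma~\ref{l.geo}(d) now gives $g(b)\le C\Lambda s$, and then $m(b)\le C\Lambda s\le\Lambda s_n$.

\smallskip
{\itshape Step 2: A stable point.} As long as \eqref{eq:stable} fails, replace $b$ by a point $b+e_{k_1}+\dots+e_{k_r}$ that violates it. Since $m\ge0$, the procedure stops, and the scales used satisfy $\sum s_{k_i}\le Cs$. The total time added is at most $(n/s_n)\sum s_{k_i}\le n$, and the vector added has expected cost at most $Cs$. By (T2), independence and Jensen's inequality, \eqref{eq:b} persists with a smaller $c$. So we may assume that $b$ is $\Lambda$-stable.

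\smallskip
{\itshape Step 3: Conclusion.} By Lemma~\ref{l.geo}(d), $\E e^{-T(b)/s}\le e^{C\Lambda}$. Hence
\[
\E e^{-T(b)/2s}\le e^{1-m(b)/2s}+e^{C\Lambda}\,\bP\big[|T(b)-m(b)|>2s\big]^{1/2}.
\]
Use Proposition~\ref{p.conc} with $\eta'$ small in terms of $\Lambda$, recalling that $s_n\le\Lambda s$. The last term is then less than half of the right hand side of \eqref{eq:b}, and $\E|T(b)-m(b)|\le s$. Consequently
\[
\frac{m(b)}{2s}+n\zeta\le C\log\Lambda,
\]
and both terms on the left are nonnegative.

Jensen's inequality gives $\E e^{-T(a)/s_n}\le e^{2t_a\zeta s/s_n}$, which proves (i) for large $\Lambda$. Also $g(b)\le Cs\log\Lambda\le n$, so $|v_b|\le V$ by \eqref{eq:V}. Finally $\E|T(b)|\le Cs_n\Lambda^{-1/2}\log\Lambda$, while $\E e^{2T(b)/s_n}\le C$ by Lemma~\ref{l.geo}(d) with $k=n/4$. The Cauchy-Schwarz inequality gives (ii) for large $\Lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.step}]
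We may assume that $\eta\le1/C_1$. Fix $\rho$, drop it from the notation, and put $s=s_n$. Thus $T$ now stands for $T_\rho$, and Lemma~\ref{l.alex} applies to its normalizations. Let $|v_a|\le1$. By \eqref{eq:P}, any $p\in\partial\ol L(v_a)$ satisfies $|p|\le P$. Part (i) of the lemma for this $p$ reads
\[
\E e^{-(T(a)-g(a))/s}\le e^{\eta t_a/n}.
\]

For the other sign we use the convex hull argument of \cite{Al}. The function $\mu(b)=s\log\E e^{T(b)/s}$ is subadditive and $\mu\ge g$. Let
\[
f(v)=\inf\{\mu(b)/t_b:\ n\le t_b\le3n,\ v_b=v\}\quad\text{for }|v|\le W,
\]
and $f=\infty$ elsewhere. The Legendre transform of $f$ satisfies $f^*\le\ol H$, and part (ii) of the lemma gives $f^*\ge\ol H-\eta s/n$ on $B_P$. If $|v|\le2$, then by \eqref{eq:P} the concave function $p\cdot v-f^*(p)$ is smaller on $\partial B_P$ than at $0$, so its maximum is attained in $B_P$. Therefore $f^{**}\le\ol L+\eta s/n$ on $B_2$.

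In the interior of $B_2$, $f^{**}$ is the convex hull of $f$. By Carath\'eodory's theorem, $a=\sum_{i=0}^d\lambda_ib_i$, where $\lambda_i\ge0$, the $b_i$ are as in the definition of $f$, and
\[
\sum\lambda_i\mu(b_i)\le g(a)+2\eta st_a/n.
\]
Put $r_i=(\lfloor\lambda_i\rfloor-1)_+$ and $a'=a-\sum r_ib_i$. Then $3\le t_{a'}\le6(d+1)n$ and $|v_{a'}|\le W$. By $\sP_W(s,n)$ and the convexity of $g$,
\[
\mu(a')\le g(a')+C_2s\le\sum(\lambda_i-r_i)\mu(b_i)+C_2s.
\]
It follows that $\mu(a)\le g(a)+C_2s+2\eta st_a/n$. Jensen's inequality with the power $1/C_2$ gives $\sP_1(C_2s,n/\eta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.fund}]
Case (I) of Proposition~\ref{p.step} shows that
\begin{equation}\label{eq:start}
\text{for each }\epsilon>0,\quad\sP_1(\epsilon k,k)\text{ holds for all large }k.
\end{equation}
Now let $Q=(2C_2W^q)^2$, and take $N_0$ and $n_0$ for $\eta=1/Q$. Increasing $N_0$, we may assume that $Q_1=QN_0$ satisfies $Q_1^{1/2-\beta}\ge2$. Case (II) says that, if
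\begin{equation}\label{eq:side}
n\ge n_0\quad\text{and}\quad n^\beta\le W^q\kappa\sqrt n\le n/N_0,
\end{equation}
and $\sP_1(\kappa\sqrt k,k)$ holds for $k\in[n/N_0,n]$, then $\sP_1(\frac\kappa2\sqrt k,k)$ holds for $k=Qn$.

Let $k_0$ be large, $k_i=Q_1^ik_0$ and $\kappa_i=2^{-i}\sqrt{k_0}/(W^qN_0)$. Then \eqref{eq:side} holds for $\kappa=\kappa_i$ and all $n\ge k_i$. We claim that $\sP_1(\kappa_i\sqrt k,k)$ holds on $[k_i,k_{i+1}]$. For $i=0$ this follows from \eqref{eq:start}. If the claim holds for $i$, then the choices $n\in[N_0k_i,k_{i+1}]$ give $\sP_1(\kappa_{i+1}\sqrt k,k)$ on $[k_{i+1},Qk_{i+1}]$. In particular the bound with $\kappa_i$ extends to $Qk_{i+1}$, and we repeat the argument until $k_{i+2}$ is reached.

We conclude that $\sP_1(Ck^{1/2-\delta},k)$ holds for all $k\ge1$, with $\delta=\log2/\log Q_1$. Take $k=t_a$ and $\rho=1+|v_a|$. This gives the estimate of the theorem for $T(a)-g(a)$, where $T$ is again the original cost. It transfers to $w_0$, since \eqref{eq:har} gives
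\[
\cL(0,(x,t))\le w_0(x,t)\le\cL(0,(x,t-1))+C,
\]
and since $|\partial_tg(x,t)|\le C(1+|x/t|^q)$.
\end{proof}

\section{The proof of Proposition \ref{p.conc}}\label{sec:conc}

Fix a $\Lambda$-stable point $b$. Let $N$ be an integer, large in terms of $\Lambda$ and $\eta'$, and assume $N_0\ge N^4$. The symbol $o(1)$ refers to $n\to\infty$ with $N$ and $N_0$ fixed, and is uniform in the other data. Put
\[
k=t_b/N,\qquad j=k/N^2,\qquad\sg(z)=g\big((z,k)+2e_j\big),\qquad\cZ=\cZ_j\cup\{x_b\}.
\]
Note that $Ns_j\le s_k$. Let $\om_i$ be the core of $[(i-1)k,ik]$, and let $X_i$ be the function \eqref{eq:X} on this interval. The cores $\om_1,\dots,\om_N$ are independent. A \emph{chain} is a sequence $x_0=0,x_1,\dots,x_N=x_b$ in $\cZ$, and
\[
G=G(\om_1,\dots,\om_N)=\min_{\text{chains}}\ \sum_{i=1}^NX_i(x_{i-1},x_i).
\]
We call a chain \emph{admissible} if $\sum\sg(x_i-x_{i-1})\le N^3s_k$. By Lemma~\ref{l.geo}(b,c), the admissible chains use at most $N^C$ points altogether.

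We use two standard facts about a function $F$ of independent variables \cite{BLM}. The Efron-Stein inequality states that $\Var F\le\sum_i\E(F^{(i)}-F)_+^2$, where $F^{(i)}$ is obtained by resampling the $i$th variable. The bounded differences inequality states that, if there are $r$ variables and each can change $F$ by at most $2R$, then $\bP[|F-\E F|\ge\lambda R\sqrt r]\le2e^{-\lambda^2/2}$.

\subsection{Insertion of slabs}
For an interval of indices $I$ and $z\in\R^d$, let $\tau_{z,I}$ apply $\tau_z$ to the cores $\om_i$ with $i\in I$ and leave the others unchanged. It preserves their joint law.

\begin{lemma}\label{l.insert}
With probability at least $1-2e^{-N}$, every minimizing chain is admissible. Moreover $\|G\|_{L^2}\le N^Cs_k$,
\begin{equation}\label{eq:GT}
\E|G-T(b)|\le C\Lambda s_k,
\end{equation}
and, for every interval $I$, $h\in[k,n]$ and $\|z\|_h\le1$,
\begin{equation}\label{eq:inv}
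\E|G-G\circ\tau_{z,I}|\le C\Lambda s_h.
\end{equation}
\end{lemma}

\begin{proof}
{\itshape Step 1: Lower bounds.} Let $f_0,\dots,f_N\in\R^{d+1}$ have positive time components. In an environment with law $\bP$, take the restriction to the $i$th core slab translated by $f_0+\dots+f_{i-1}$, and translate it back. The resulting $N$-tuple has the law of $(\om_1,\dots,\om_N)$. Conditioning $T(b+\sum f_i)$ on this tuple therefore defines a function $\Psi(\om_1,\dots,\om_N)$ with mean $m(b+\sum f_i)$.

Take $f_0=f_N=e_j$ and $f_i=2e_j$ otherwise. Along any chain, the translated costs in \eqref{eq:X2} then fit end to end, and each is independent of the other cores. By (T2), $\Psi\le G$. Stability and Lemma~\ref{l.geo}(d) give
\begin{equation}\label{eq:EG}
\E G\ge m(b+2Ne_j)\ge m(b)-2\Lambda s_k,\qquad\|G_-\|_{L^2}\le CNs_k.
\end{equation}
The same argument applies to the minimum $G_{i,r}(x,y)$ of $X_{i+1}+\dots+X_{i+r}$ along sequences from $x$ to $y$. For later use we record the consequence that, if $rk\le h\le n$,
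\begin{equation}\label{eq:sub}
\E\exp\Big(\frac{c_0\,g\big((y-x,rk)+2re_j\big)-G_{i,r}(x,y)}{s_h}\Big)\le C.
\end{equation}

\smallskip
{\itshape Step 2: Upper bounds.} Consider all sequences $y_0=0,x_1,y_1,\dots,x_N$ in $\cZ$. By \eqref{eq:X2} and Lemma~\ref{l.geo},
\[
\E\sum_{\text{sequences}}\exp\Big(\frac1{s_k}\sum_i\Big(\frac{c_0}2\sg(x_i-y_{i-1})-X_i(y_{i-1},x_i)\Big)-\sum_i\|y_i-x_i\|_k\Big)\le(CN^{4d})^N.
\]
Also $g(b)\le\Lambda Ns_k$. Hence, on an event of probability at least $1-2e^{-N}$, we have $T(b)\le N^2s_k$ and every sequence satisfies
\begin{equation}\label{eq:seq}
\sum_iX_i(y_{i-1},x_i)\ge\frac{c_0}2\sum_i\sg(x_i-y_{i-1})-s_k\sum_i\|y_i-x_i\|_k-N^2s_k.
\end{equation}

On this event, apply (T3) to $T(b)$. Its error is $o(1)s_k$, because $|v_b|^q\le C\Lambda$. Round $x_i'$ and $y_i'$ to $\cZ$, and combine \eqref{eq:X1} with \eqref{eq:seq}. Since $s_k\|z\|_k\le C|z|$, we get $\sum|y_i'-x_i'|^q\le CN^2s_k$. It follows that
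\[
\|y_i'-x_i'\|_j\le C(N^2s_k)^{1/q}/s_j=o(1).
\]
We may therefore use the same point of $\cZ$ for $x_i'$ and $y_i'$ in \eqref{eq:X1}. This yields $G\le T(b)+Cs_k$, and then \eqref{eq:seq} shows that minimizing chains are admissible.

In particular an admissible chain exists. Fix one, choose $x',y'$ in \eqref{eq:X} on the segment from $(x,t)-e_j$ to $(y,t')+e_j$, and use Lemma~\ref{l.geo}(d). This gives $\|G_+\|_{L^2}\le CN^3s_k$, and $T(b)$ obeys the same $L^2$ bound. The exceptional event is thus negligible, and $\E(G-T(b))_+\le Cs_k$. Together with \eqref{eq:EG} this proves \eqref{eq:GT}.

\smallskip
{\itshape Step 3: Translations.} In Step 1, add $e_h+z$ to the vector $f_i$ just before $I$ and $e_h-z$ to the one just after $I$. Call the resulting function $\Psi^z$. By (T2) and Lemma~\ref{l.geo}(a), $\Psi^z\le G+6s_h$. By stability and \eqref{eq:GT},
\[
\E\Psi^z=m(b+2Ne_j+2e_h)\ge\E G-C\Lambda s_h.
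\]
Hence $\E|G-\Psi^z|\le C\Lambda s_h$. Cores are unbounded in space, so the $\sigma$-algebra on which we condition does not depend on $z$, and $\Psi^z\circ\tau_{z,I}=\Psi^0$. Now \eqref{eq:inv} follows from the triangle inequality.
\end{proof}

\subsection{The first case}
Here we need only that no single step of the optimal chain carries a fixed fraction of the cost. This is a discrete version of the higher integrability of minimizers in \cite{CC}.

\begin{proof}[Proof of Proposition~\ref{p.conc} in case {\upshape(I)}]
By (T1), \eqref{eq:X1} and \eqref{eq:X2},
\[
k(c|v|^q-C)\le X_i(x,x+kv)\le Ck(1+|v|^q).
\]
For a minimizing chain put $v_i=(x_i-x_{i-1})/k$ and $E(I)=\sum_{i\in I}|v_i|^q$. Replacing the chain on an interval $I'$ by a segment rounded to $\cZ$ shows that
\[
E(I')\le C|I'|+C|I'|^{1-q}\Big|\sum_{i\in I'}v_i\Big|^q.
\]
In particular $E(\{1,\dots,N\})\le C\Lambda N$. Let $I\subset I'$ and $|I'|=M_0|I|$, with $M_0$ a large constant. H\"older's inequality gives
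\[
E(I)\le E(I')\le C|I'|+\tfrac12E(I)+C\big(E(I')-E(I)\big),
\]
so $E(I)\le\vartheta(E(I')+|I'|)$ for a constant $\vartheta<1$. Taking $N$ to be a power of $M_0$ and iterating, we find $\max_i|v_i|^q\le C\Lambda N^{1-c}$.

Resampling $\om_i$ increases $G$ by at most $Ck(1+|v_i|^q)$. By the Efron-Stein inequality, $\Var G\le C\Lambda^2N^{-c}n^2$. Since $s_n=C_1n$, this and \eqref{eq:GT} give the claim for large $N$.
\end{proof}

\subsection{Localization in space}
We now assume (II), and we measure $T,m,g,X_i$ and $G$ in units of $s_k$. Thus $s_{rk}=\sqrt r$. Let $R=C_3\log N$, with $C_3$ a large constant, and assume that $R\ge\Lambda$.

An \emph{edge} is a triple $(i,x,y)$ that occurs as $(i,x_{i-1},x_i)$ in an admissible chain. Since $N_0\ge N^4$, for an edge the velocity of $(y-x,k)+2e_j$ lies in $\{\ol L\le1\}\subset B_V$. We may therefore use $\sP_W$ in \eqref{eq:X2}, and also in \eqref{eq:X} with $x',y'$ on the segment. This gives
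\begin{equation}\label{eq:Xexp}
\E e^{|X_i(x,y)-\sg(y-x)|}\le C.
\end{equation}

\begin{lemma}\label{l.local}
For each edge there is a random variable $\wh X_i(x,y)$ that satisfies $|\wh X_i(x,y)-\sg(y-x)|\le R$ and depends only on $\om_i$ over the spatial region
\[
U(x,y)=\big\{x':\ \|x'-x\|_k<C_4(R+\sg(y-x))\big\},
\]
where $C_4$ is a constant, such that $\sum_{\text{\upshape edges}}\E|\wh X_i-X_i|\le N^{-2}$.
\end{lemma}

\begin{proof}
By stationarity we may take $i=1$ and $x=0$.

\smallskip
{\itshape Step 1: A maximal inequality.} Let
\[
Y^+(a)=\inf_{x'}\big\{m(e_j+x')+T^*((x',0),a)\big\},\qquad Y^-(a)=\inf_{y'}\big\{T^*(a,(y',k))+m(e_j+y-y')\big\},
\]
for integer times $t_a$ in $[0,k+2]$ and $[0,k]$ respectively. We claim that, for a constant $c_1>0$ and with probability at least $1-Ce^{-R}$, all such $a$ satisfy
\begin{equation}\label{eq:Y}
Y^+(a)\ge c_1\|x_a\|_k-R,\qquad Y^-(a)\ge c_1\|x_a-y\|_k-R.
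\end{equation}

We treat $Y^+$; the proof for $Y^-$ is the same with time reversed. For $t_a<5$, the bound follows from $m\ge g$ and Lemma~\ref{l.geo}(b). For $z\in\cZ_k$, let $E_{z,t}$ be the event that $t$ is the first time at which the bound fails at a point $a$ with $\|x_a-z\|_k\le1$. It belongs to $\cF(\R^d\times[1,t-1])$. On this event, join $-e_j$ to $(z,2k)+e_k$ by passing through the offending points $(x',0)$ and $a$, and then through $(x_a,2k)$. All pieces except the one from $(x',0)$ to $a$ are independent of that $\sigma$-algebra, and the last two have mean at most $C$. By (T2) and Jensen's inequality,
\[
\E\exp\big(-T(-e_j,(z,2k)+e_k)\big)\ge e^{R-c_1\|z\|_k-C}\sum_t\bP[E_{z,t}].
\]
By Lemma~\ref{l.geo}, the left hand side is at most $Ce^{-2c_1\|z\|_k}$ if $c_1$ is small. Summing over $z$ proves the claim.

\smallskip
{\itshape Step 2.} Write $X=X_1(0,y)$ and $U=U(0,y)\times(-k,3k)$, and let $\cF'=\cF(U\cap\{1\le t\le k-1\})$. Let $\om$ and $\om'$ be environments with law $\bP$ that agree on $U\cap\{1\le t\le k-1\}$ and are conditionally independent given $\cF'$. With probability at least $1-Ce^{-R}$, \eqref{eq:Y} holds for both and $X(\om')\le\sg(y)+R$.

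On this event, apply (T4) to nearly optimal points $(x',0)$, $(y',k)$ for $X(\om')$. Their velocity is bounded, by (T1) and $m\ge0$, so the error in (T4) is $o(1)$. If the second term realized the minimum in (T4), we would get
\[
c_1\big(C_4(R+\sg(y))-1\big)-2R\le\sg(y)+R+o(1),
\]
which is false for large $C_4$. Hence $X(\om)\le X(\om')+o(1)$. By symmetry and \eqref{eq:Xexp},
\[
\E\big|X-\E[X|\cF']\big|\le Ce^{-R/2}+o(1).
\]
Let $\wh X$ be $\E[X|\cF']$ truncated to $[\sg(y)-R,\sg(y)+R]$. By \eqref{eq:Xexp}, the same bound holds for $\E|X-\wh X|$. There are at most $N^C$ edges, so it suffices to take $C_3$ large.
\end{proof}

Let $F$ be the minimum of $\sum\wh X_i(x_{i-1},x_i)$ over admissible chains, and fix a rule to break ties. Lemmas~\ref{l.insert} and~\ref{l.local} give $\E|F-G|\le1$, so \eqref{eq:GT} and \eqref{eq:inv} hold for $F$ as well. Each core can change $F$ by at most $2R$. In particular $\E|F|\le CR\sqrt N$.

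For an interval of indices $\Gamma$, let $S_\Gamma$ be the union of the regions $U(x_{i-1},x_i)$, $i\in\Gamma$, along the optimal chain for $F$.

\begin{lemma}\label{l.width}
Let $\ell\le N/3$ divide $N$, and split $\{1,\dots,N\}$ into intervals $\Gamma$ of length $\ell$. For $1\le M\le N$, let $p_\Gamma$ be the probability that $S_\Gamma$ has diameter larger than $M$ in the norm $\|\cdot\|_{\ell k}$. Then the average of $p_\Gamma$ over $\Gamma$ is at most $CR/M$.
\end{lemma}

\begin{proof}
By \eqref{eq:sub} and Lemma~\ref{l.local}, with probability at least $1-1/N$ we have $\sum_{\text{edges}}|\wh X_i-X_i|\le1$ and
\[
G_{i,r}(x,y)\ge c_0\,g\big((y-x,rk)+2re_j\big)-R\sqrt\ell
\]
for all $i$, all $r\le\ell$, and all points $x,y$ of admissible chains. Let $\Gamma=\{i_0+1,\dots,i_0+\ell\}$ and $i\in\Gamma$. Apply the last inequality to the step $i$ of the optimal chain, and to its parts in $\Gamma$ before and after this step. With Lemma~\ref{l.geo}(b,c), this gives
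\[
\sum_{i'\in\Gamma}X_{i'}(x_{i'-1},x_{i'})\ge c\sqrt\ell\,\|x_{i-1}-x_{i_0}\|_{\ell k}+c_0\sg(x_i-x_{i-1})-CR\sqrt\ell.
\]
Since $\|\cdot\|_{\ell k}\le\ell^{-1/2}\|\cdot\|_k$, the maximum of the right hand side over $i\in\Gamma$ is at least $\sqrt\ell\,(c\diam S_\Gamma-CR)$. Summing over $\Gamma$, we obtain on our event
\[
\sum_\Gamma\diam S_\Gamma\le C\ell^{-1/2}(|F|+1)+CRN/\ell.
\]
The right hand side has mean at most $CRN/\ell$, and Markov's inequality concludes the proof.
\end{proof}

\subsection{The variance estimate}
Assumption (P3) enters only through the following observation.

\begin{lemma}\label{l.mix}
Let $r\ge1$, and let $Z_1,\dots,Z_r$ take values in $[-r,r]^r$. Suppose that, for each $\nu$, $|\bP[E\cap E']-\bP[E]\bP[E']|\le\epsilon$ whenever $E\in\sigma(Z_1,\dots,Z_{\nu-1})$ and $E'\in\sigma(Z_\nu)$. Let $\varphi$ be $r$-Lipschitz for the maximum norm, and let $\varphi_\nu$ be its supremum over the $\nu$th variable. Then
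\[
\Var\varphi(Z)\le\sum_\nu\E\big(\varphi_\nu(Z)-\varphi(Z)\big)^2+1,
\]
provided that $\epsilon$ is small in terms of $r$.
\end{lemma}

\begin{proof}
After rounding to a fine finite grid, the joint law of the $Z_\nu$ is close in total variation to the product of its marginals. For the product law the inequality holds without the last term, by Efron-Stein. Both sides are continuous in the law, uniformly over $r$-Lipschitz functions.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.conc} in case {\upshape(II)}]
Let $J$ be large and choose
\[
M=2^J,\qquad N=M^{10J},\qquad\text{so that }R\le CJ^2.
\]
A \emph{block of level $r$} is an element of the partition of $\{1,\dots,N\}$ into intervals of length $M^{10r}$. Fix $0\le r<J$ and put $K=M^{10r}$. For a block $D$ of level $r$, contained in the block $I$ of level $r+1$, define
\[
\Pi_D=\E[\,\cdot\,|\,\om_{I^c},\om_D]-\E[\,\cdot\,|\,\om_{I^c}].
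\]
Here $\om_D=(\om_i)_{i\in D}$, and similarly for other sets. For a given $I$, the $\Pi_D$ are mutually orthogonal projections in $L^2$. The main point is the estimate
\begin{equation}\label{eq:key}
\sum_{D\text{ of level }r}\|\Pi_DF\|_{L^2}^2\le CR^5N/M.
\end{equation}

\smallskip
{\itshape Step 1: Averaging over translations.} Put $\ell=MK$. Choose $z_0,\xi\in\R^d$ with $\xi\cdot z_0=\|z_0\|_{\ell k}=1$ and $|\xi\cdot x|\le\|x\|_{\ell k}$ for all $x$. By Lemma~\ref{l.geo}(b), $|\xi|=o(1)$. Let $z$ be uniformly distributed on $\{z_0,2z_0,\dots,M^3z_0\}$ and independent of the cores. Fix $I$, put $F_z=F\circ\tau_{z,I}$, and let $\ol F$ be the average of $F_z$ over $z$.

By Lemma~\ref{l.geo}(c), $\|z\|_h\le1$ for $h=M^7Kk$. So \eqref{eq:inv} gives $\|F-F_z\|_{L^1}\le CR(M^7K)^{1/2}$. The functions $F$ and $F_z$ have the same conditional mean given $\om_{I^c}$, so the bounded differences inequality gives $\|F-F_z\|_{L^4}\le CR(M^{10}K)^{1/2}$. By interpolation,
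\begin{equation}\label{eq:avg}
\sum_{D\subset I}\|\Pi_D(F-\ol F)\|_{L^2}^2\le\|F-\ol F\|_{L^2}^2\le CR^2M^9K=CR^2|I|/M.
\end{equation}

\smallskip
{\itshape Step 2: Few blocks can predict the position of the chain.} Split $I$ into intervals $\Gamma$ of length $\ell$, each made of $M$ blocks $D$, and fix one of them. Consider the bands
\[
\mathcal B_\nu=\{x:\ \nu M^2<\xi\cdot x<(\nu+1)M^2-1\},\qquad\nu\in\Z.
\]
On $\Gamma$, the optimal chain for $F_z$ reads the cores over the region $S_\Gamma\circ\tau_{z,I}+z$. Let $\mathsf n$ be the index of the band containing this region, and put $\mathsf n=*$ if there is no such band. The translated cores are independent of $z$, and $\xi\cdot z$ is uniform on $\{1,\dots,M^3\}$. Therefore
\begin{equation}\label{eq:band}
\pi(\nu):=\bP[\mathsf n=\nu\,|\,\om_{I^c}]\le1/M,\qquad\bP[\mathsf n=*]\le p_\Gamma+C/M.
\end{equation}
Let $\pi_D(\nu)=\bP[\mathsf n=\nu\,|\,\om_{I^c},\om_D]$. The differences $\pi_D(\nu)-\pi(\nu)$, $D\subset\Gamma$, are orthogonal projections of $\mathbf 1_{\{\mathsf n=\nu\}}$ on mutually orthogonal subspaces. By Bessel's inequality,
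\begin{equation}\label{eq:bessel}
\sum_{D\subset\Gamma}\sum_{\nu\in\Z}\E\,\pi_D(\nu)^2\le\sum_{\nu\in\Z}\bP[\mathsf n=\nu]+M\sum_{\nu\in\Z}\E\,\pi(\nu)^2\le2.
\end{equation}

\smallskip
{\itshape Step 3: Decorrelation in space.} Fix $D\subset\Gamma$. Let $F_z^D$ be the minimum defining $F_z$, restricted to those chains for which the regions $U(x_{i-1},x_i)+z$, $i\in D$, lie in a single band; it is $\infty$ if there are none. Let $\mathsf n_D$ be the band of a minimizer. On $\{\mathsf n\ne*\}$ we have $F^D_z=F_z$, and we take $\mathsf n_D=\mathsf n$.

Put $F_z^0=\E[F_z\,|\,z,\om_{D^c}]$, and let $\Phi$ be $F_z^D-F_z^0$ truncated to $[-R^2\sqrt K,R^2\sqrt K]$. By the bounded differences inequality and \eqref{eq:band},
\begin{equation}\label{eq:trunc}
\E|F_z-F_z^0-\Phi|^2\le CR^4K(p_\Gamma+1/M).
\end{equation}

Let $\varphi=\E[\Phi\,|\,\om_{I^c},\om_D]$. Let $Z_\nu$ list the variables $\wh X_i(x,y)\circ\tau_{z'}-\sg(y-x)$, for all edges with $i\in D$ and all values $z'$ of $z$ such that $U(x,y)+z'\subset\mathcal B_\nu$. There are at most $N^C$ such variables in total, all in $[-R,R]$. For fixed $\om_{I^c}$, the formula for $\Phi$ exhibits $\varphi$ as an $N$-Lipschitz function of the vectors $Z_\nu$. The gaps between the bands have width $1/|\xi|$, which tends to infinity with $n$. By (P3), Lemma~\ref{l.mix} applies for large $n$.

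A change of $Z_\nu$ can increase $\Phi$ only if $\mathsf n_D=\nu$, since otherwise the value of the minimizing chain is unaffected. Hence
\[
\varphi_\nu-\varphi\le2R^2\sqrt K\ \bP[\mathsf n_D=\nu\,|\,\om_{I^c},\om_D],
\]
and so
\[
\E\Var(\varphi\,|\,\om_{I^c})\le CR^4K\Big(\sum_\nu\E\,\pi_D(\nu)^2+\bP[\mathsf n=*]+\frac1M\Big).
\]
To obtain the error $1/M$ here, we have applied Lemma~\ref{l.mix} to $M\varphi$. The projection $\Pi_D$ annihilates the average of $F^0_z$ over $z$, which does not depend on $\om_D$. In view of \eqref{eq:band} and \eqref{eq:trunc}, it follows that
\[
\|\Pi_D\ol F\|_{L^2}^2\le CR^4K\Big(\sum_\nu\E\,\pi_D(\nu)^2+p_\Gamma+\frac1M\Big).
\]
By \eqref{eq:bessel}, the sum over $D\subset\Gamma$ is at most $CR^4|\Gamma|(p_\Gamma+1/M)$. We sum over $\Gamma$ and $I$, and use \eqref{eq:avg} and Lemma~\ref{l.width}. This proves \eqref{eq:key}.

\smallskip
{\itshape Step 4: Summation over the levels.} Let $F=\sum_{S\subset\{1,\dots,N\}}F^S$ be the orthogonal (Hoeffding) decomposition with respect to the cores, so that $\E[F\,|\,\om_{S'}]=\sum_{S\subset S'}F^S$. Let $n_r(S)$ be the number of blocks of level $r$ that meet $S$, and put
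\[
\cE_r=\sum_Sn_r(S)\|F^S\|_{L^2}^2.
\]
Then $\cE_J=\Var F$ and $\cE_0=\sum_i\E\Var(F\,|\,\om_{\{i\}^c})\le R^2N$.

The difference $2n_{r+1}(S)-n_r(S)$ is at most the number of blocks of level $r+1$ in which $S$ meets exactly one block of level $r$. The sum over $S$ of this number, weighted by $\|F^S\|^2_{L^2}$, is exactly the left hand side of \eqref{eq:key}. Thus $\cE_{r+1}\le\frac12\cE_r+CR^5N/M$, and
\[
\Var F\le\big(2^{-J}R^2+CR^5/M\big)N\le CJ^{10}2^{-J}N.
\]
In our units $s_n\ge\sqrt{N/3}$ and $\E|T(b)-F|\le C\Lambda$. Therefore
\[
\E|T(b)-m(b)|\le C\big(\Lambda N^{-1/2}+J^52^{-J/2}\big)s_n\le\eta's_n
\]
when $J$ is large. The choice of $J$, and hence of $N$ and $N_0$, does not depend on $\mathsf a$.
\end{proof}

\section{The proof of Theorem \ref{t.rate}}\label{sec:rate}

We return to the original cost, and constants may now depend on $R$ and $\mathsf a$. Put $n=1/\ep$, $u(x,t)=nu^\ep(x/n,t/n)$ and $f(x)=nu_0(x/n)$. Then $u$ solves \eqref{eq:one} with the $R$-Lipschitz data $f$. The same rescaling of $\ol u$ is given by the Hopf-Lax formula
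\[
\ol U(x,t)=\min_y\{f(y)+g(x-y,t)\}.
\]
The function $\ol U$ is Lipschitz. By (T1) we can choose $C_5$ so large that, for $t\ge1$, the minimum is attained in $B_{C_5t-1}(x)$ and
\begin{equation}\label{eq:far}
f(y)+\cL((y,0),(x,t))\ge\ol U(x,t)+|x-y|\quad\text{if }|x-y|\ge C_5t.
\end{equation}

Let $\mathcal M$ be the maximum of $|\cL((y,0),(x,t))-g(x-y,t)|$ over $x,y\in\Y$ and integers $t\ge1$ with $|x|,t\le Rn+2$ and $|x-y|\le C_5t$. It does not depend on $u_0$. There are at most $Cn^{2d+1}$ terms, so the estimate for $T$ in the proof of Theorem~\ref{t.fund} gives
\begin{equation}\label{eq:M}
\E\exp\Big(\frac{\mathcal M}{Cn^{1/2-\delta}\log(2+n)}\Big)\le2.
\end{equation}

Let $|x|\le Rn$ and $3\le t\le Rn$, and let $\hat x\in\Y$ be a nearest point to $x$. Choose $y\in\Y$ nearest to a minimizer for $\ol U(\hat x,\lfloor t\rfloor-1)$. By \eqref{eq:har} and \eqref{eq:max},
\[
u(x,t)\le f(y)+\cL\big((y,0),(\hat x,\lfloor t\rfloor-1)\big)+C\le\ol U(x,t)+\mathcal M+C.
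\]
In the other direction, \eqref{eq:har} gives $u(x,t)\ge u(\hat x,\lfloor t\rfloor+2)-C$. We apply Lemma~\ref{l.super} with $k=Rn+2$, using $\mathcal M$ for the near terms and \eqref{eq:far} for the others. The result is
\[
u(x,t)\ge\ol U(x,t)-\mathcal M-C\theta^{-1}\log(2+n)\ge\ol U(x,t)-\mathcal M-Cn^\alpha.
\]
For $t\le3$, comparison with a mollification of $f$ at unit scale shows that $|u-\ol U|\le C$.

Undoing the scaling, we have $|u^\ep-\ol u|\le\ep(\mathcal M+Cn^\alpha)$ on $B_R\times[0,R]$. By \eqref{eq:M}, the theorem holds with any exponent smaller than both $1/2-\alpha$ and the exponent of Theorem~\ref{t.fund}. \qed

\begin{thebibliography}{99}

\bibitem{Al} K.~S. Alexander, Approximation of subadditive functions and convergence rates in limiting-shape results, \emph{Ann. Probab.} 25 (1997), 30--55.

\bibitem{AZ} K.~S. Alexander and N. Zygouras, Subgaussian concentration and rates of convergence in directed polymers, \emph{Electron. J. Probab.} 18 (2013).

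\bibitem{AC} S.~N. Armstrong and P. Cardaliaguet, Quantitative stochastic homogenization of viscous Hamilton-Jacobi equations, \emph{Comm. Partial Differential Equations} 40 (2015), 540--600.

\bibitem{ACS} S.~N. Armstrong, P. Cardaliaguet and P.~E. Souganidis, Error estimates and convergence rates for the stochastic homogenization of Hamilton-Jacobi equations, \emph{J. Amer. Math. Soc.} 27 (2014), 479--540.

\bibitem{AT1} S.~N. Armstrong and H.~V. Tran, Stochastic homogenization of viscous Hamilton-Jacobi equations and applications, \emph{Anal. PDE} 7 (2014), 1969--2007.

\bibitem{AT2} S.~N. Armstrong and H.~V. Tran, Viscosity solutions of general viscous Hamilton-Jacobi equations, \emph{Math. Ann.} 361 (2015), 647--687.

\bibitem{BK} Y. Bakhtin and K. Khanin, On global solutions of the random Hamilton-Jacobi equations and the KPZ problem, \emph{Nonlinearity} 31 (2018), R93--R121.

\bibitem{BQS} M. Bal\'azs, J. Quastel and T. Sepp\"al\"ainen, Fluctuation exponent of the KPZ/stochastic Burgers equation, \emph{J. Amer. Math. Soc.} 24 (2011), 683--708.

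\bibitem{BSS} R. Basu, V. Sidoravicius and A. Sly, Rotationally invariant first passage percolation: breaking the $n/\log n$ variance barrier, arXiv:2604.01214.

\bibitem{BKS} I. Benjamini, G. Kalai and O. Schramm, First passage percolation has sublinear distance variance, \emph{Ann. Probab.} 31 (2003), 1970--1978.

\bibitem{BLM} S. Boucheron, G. Lugosi and P. Massart, \emph{Concentration Inequalities}, Oxford University Press, 2013.

\bibitem{CC} P. Cannarsa and P. Cardaliaguet, H\"older estimates in space-time for viscosity solutions of Hamilton-Jacobi equations, \emph{Comm. Pure Appl. Math.} 63 (2010), 590--629.

\bibitem{CS} P. Cardaliaguet and L. Silvestre, H\"older continuity to Hamilton-Jacobi equations with superquadratic growth in the gradient and unbounded right-hand side, \emph{Comm. Partial Differential Equations} 37 (2012), 1668--1688.

\bibitem{Ch} S. Chatterjee, Superconcentration in surface growth, \emph{Random Structures Algorithms} 62 (2023), 304--334.

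\bibitem{CIL} M.~G. Crandall, H. Ishii and P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, \emph{Bull. Amer. Math. Soc.} 27 (1992), 1--67.

\bibitem{GJTZ} X. Guo, W. Jing, H.~V. Tran and Y.~P. Zhang, Quantification of ergodicity for Hamilton-Jacobi equations in a dynamic random environment, arXiv:2604.00315.

\bibitem{IS} C. Imbert and L. Silvestre, An introduction to fully nonlinear parabolic equations, in \emph{An Introduction to the K\"ahler-Ricci Flow}, Lecture Notes in Math. 2086, Springer, 2013, 7--88.

\bibitem{JST} W. Jing, P.~E. Souganidis and H.~V. Tran, Stochastic homogenization of viscous superquadratic Hamilton-Jacobi equations in dynamic random environment, \emph{Res. Math. Sci.} 4 (2017); arXiv:1606.06409.

\bibitem{KPZ} M. Kardar, G. Parisi and Y.-C. Zhang, Dynamic scaling of growing interfaces, \emph{Phys. Rev. Lett.} 56 (1986), 889--892.

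\bibitem{Ke} H. Kesten, On the speed of convergence in first-passage percolation, \emph{Ann. Appl. Probab.} 3 (1993), 296--338.

\bibitem{KRV} E. Kosygina, F. Rezakhanlou and S.~R.~S. Varadhan, Stochastic homogenization of Hamilton-Jacobi-Bellman equations, \emph{Comm. Pure Appl. Math.} 59 (2006), 1489--1521.

\bibitem{KV} E. Kosygina and S.~R.~S. Varadhan, Homogenization of Hamilton-Jacobi-Bellman equations with respect to time-space shifts in a stationary ergodic medium, \emph{Comm. Pure Appl. Math.} 61 (2008), 816--847.

\bibitem{LL} J.-M. Lasry and P.-L. Lions, Nonlinear elliptic equations with singular boundary conditions and stochastic control with state constraints I, \emph{Math. Ann.} 283 (1989), 583--630.

\bibitem{LS} P.-L. Lions and P.~E. Souganidis, Homogenization of ``viscous'' Hamilton-Jacobi equations in stationary ergodic media, \emph{Comm. Partial Differential Equations} 30 (2005), 335--375.

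\bibitem{MN} I. Matic and J. Nolen, A sublinear variance bound for solutions of a random Hamilton-Jacobi equation, \emph{J. Stat. Phys.} 149 (2012), 342--361.

\bibitem{RT} F. Rezakhanlou and J.~E. Tarver, Homogenization for stochastic Hamilton-Jacobi equations, \emph{Arch. Ration. Mech. Anal.} 151 (2000), 277--309.

\bibitem{Sch} R.~W. Schwab, Stochastic homogenization of Hamilton-Jacobi equations in stationary ergodic spatio-temporal media, \emph{Indiana Univ. Math. J.} 58 (2009), 537--581.

\bibitem{So} P.~E. Souganidis, Stochastic homogenization of Hamilton-Jacobi equations and some applications, \emph{Asymptot. Anal.} 20 (1999), 1--11.

\end{thebibliography}

\end{document}
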